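\documentclass[12pt,a4paper,twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\DeclareMathOperator{\vol}{vol}
\newcommand*{\defeq}{\coloneqq}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}

\begin{document}
\title[An optimal Miyaoka inequality for Fano varieties]
{An optimal Miyaoka inequality for canonical Fano varieties
and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Fano variety of dimension $d\geq 2$ with at worst canonical
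singularities. We prove that its second stringy and orbifold Chern classes
satisfy
\[ c_2^{str}(X).c_1(X)^{d-2}\;\geq\; c_2^{orb}(X).c_1(X)^{d-2}
\;\geq\; \tfrac{11}{36}\,c_1(X)^d . \]
Neither stability nor a condition on the Picard number is assumed, and the
constant in the second inequality is optimal. For Gorenstein Fano varieties
that are toric, or $\Q$-factorial of Picard number one, we find the optimal
constant in each dimension in terms of the Sylvester sequence. As an
application we obtain an asymptotically sharp lower bound for the sum that
generalizes the numbers $12$ and $24$ to reflexive polytopes of arbitrary
dimension.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

The Chern classes of a $d$-dimensional K\"ahler--Einstein Fano manifold satisfy
the Miyaoka--Yau inequality
\[ c_2.c_1^{d-2}\geq \frac{d}{2(d+1)}\,c_1^d . \]
Tian \cite{Tia92} related this inequality to the semistability of a natural
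extension of the tangent bundle, and Greb, Kebekus, and Peternell
\cite{GKP22} developed this point of view for singular varieties. A general
Fano variety has no such stability property, and the inequality fails already
for $\PP(1,1,1,3)$. It is therefore natural to ask for the best inequality
\begin{equation}\label{question}
c_2.c_1^{d-2}\geq \gamma\cdot c_1^d,\qquad \gamma>0,
\end{equation}
that holds for {\em all} Fano varieties with mild singularities.

An inequality of this kind is a key step in Kawamata's proof of the
boundedness of $\Q$-Fano threefolds \cite{Kaw92}. Iwai, Jiang, and Liu
\cite{IJL23} proved \eqref{question} for terminal weak Fano varieties with a
non-explicit constant depending on $d$. Explicit constants for Fano manifolds
of Picard number one were found by J.~Liu \cite{Liu19}. The result closest to
ours is due to H.~Liu and J.~Liu \cite{LL25}, who obtained $\gamma=1/4$ for
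$\Q$-factorial canonical Fano varieties of Picard number one.

In this paper, we determine the best constant that is valid in all dimensions
and for all Picard numbers. Our starting point was the work of Batyrev and
Schaller \cite{BS17} on stringy Chern classes of toric varieties. They showed
that the identities relating reflexive polytopes $\Delta$ of dimension $2$ and
$3$ to the numbers $12$ and $24$ are special cases of a formula for the sum
\begin{equation}\label{LWsum}
\sum_{\theta\preceq\Delta,\ \dim(\theta)=d-2} v(\theta)\cdot v(\theta^*),
\end{equation}
where $\theta^*$ is the dual face and $v$ is the normalized lattice volume.
For $d\geq4$ this sum is not constant, and one would like to know how small it
can be. It equals $c_2^{str}.c_1^{d-2}$ for the Gorenstein toric Fano variety
with moment polytope $\Delta$, so this is a case of question \eqref{question}.

\medskip

We work over $\C$. A {\em canonical Fano variety} is a normal projective
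variety $X$ with at worst canonical singularities such that $-K_X$ is an ample
$\Q$-Cartier divisor. Let
\[ s_1=2,\quad s_2=3,\quad s_3=7,\quad s_4=43,\quad\ldots,\quad
s_{k+1}=s_1\cdots s_k+1 \]
be the {\em Sylvester sequence}. It satisfies
$\frac1{s_1}+\ldots+\frac1{s_k}+\frac{1}{s_{k+1}-1}=1$. We put
\[ \gamma_d\defeq\frac12\bigg(1-\sum_{i=1}^d\frac1{s_i^2}
-\frac1{(s_{d+1}-1)^2}\bigg). \]
These numbers increase with $d$. One has
\[ \gamma_2=\frac{11}{36}=0.30555\ldots,\qquad \gamma_3=0.30895\ldots,\qquad
\gamma_\infty\defeq\lim_{d\to\infty}\gamma_d=0.30896\ldots \]
Our main result (Theorem \ref{main}) states that every canonical Fano variety
of dimension $d\geq 2$ satisfies
\begin{equation}\label{mainineq}
c_2^{str}(X).c_1(X)^{d-2}\;\geq\; c_2^{orb}(X).c_1(X)^{d-2}
\;\geq\;\frac{11}{36}\,c_1(X)^d .
\end{equation}
The second inequality is an equality for $\PP(1,2,3)$. Moreover, in high
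dimensions one cannot replace $11/36$ by any number larger than
$\gamma_\infty$, not even for the stringy Chern class.

The paper is organized as follows:

In Section \ref{section1}, we reduce the problem to bounds for the
Harder--Narasimhan slopes $p_1\geq\ldots\geq p_{d+1}$ of the Atiyah extension
of the tangent sheaf, normalized by $\sum p_i=1$. Combining slope bounds with
the Bogomolov inequality is the method of \cite{Kaw92,IJL23,LL25}, where it is
applied to the tangent sheaf itself.

In Section \ref{section2}, we study foliations with positive slopes
$q_1,\ldots,q_j$ on a polarized variety $(X,H)$ of dimension $d>j$. Their
leaves are algebraic by a theorem of Bogomolov--McQuillan and Bost. We prove
that the closure $F$ of a general leaf satisfies
\[ H^j.F\leq \frac1{q_1\cdots q_j}. \]

In Section \ref{section3}, we show that $p_1\leq1/2$ and $p_1+p_2\leq5/6$ for
every canonical Fano variety, and we deduce \eqref{mainineq}. The second bound
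comes from the minimal model program on $2$-dimensional leaves. We also derive
consequences for weak Fano varieties and Calabi--Yau hypersurfaces.

In Section \ref{section4}, we prove that
\begin{equation}\label{sharpineq}
c_2^{orb}(X).c_1(X)^{d-2}\geq\gamma_d\cdot c_1(X)^d
\end{equation}
if $X$ is in addition Gorenstein and $\Q$-factorial of Picard number one. This
is optimal for every $d$.

In Section \ref{section5}, we prove \eqref{sharpineq} for all Gorenstein toric
Fano varieties. It follows that the sum \eqref{LWsum} is at least
$\gamma_d\cdot v(\Delta)$, and that the minimum of its ratio to $v(\Delta)$
tends to $\gamma_\infty$. We do not know whether \eqref{sharpineq} holds for
all canonical Fano varieties of dimension $d\geq3$. So for fixed $d\geq 3$ the
optimal constant for $c_2^{orb}$ is determined here only up to the interval
$[\gamma_2,\gamma_d]$.

\section{Second Chern classes and slopes of the Atiyah sheaf}\label{section1}

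Let $X$ be a normal projective variety of dimension $d$ and $H$ an ample
$\Q$-Cartier divisor. We normalize the degree of a Weil divisor $D$ by
\[ \deg D\defeq \frac{D.H^{d-1}}{H^d}, \]
and we put $\deg\cF\defeq\deg c_1(\cF)$ for a torsion-free sheaf $\cF$. The
{\em slopes} of $\cF$ are the numbers $\deg/\mathrm{rank}$ of the quotients of
its Harder--Narasimhan filtration, each repeated according to the rank and
listed in nonincreasing order. Their sum is $\deg\cF$. We use freely that
tensor products of semistable sheaves are semistable modulo torsion, and that
Harder--Narasimhan filtrations are compatible with restriction to general
complete intersections of high degree.

For the rest of this section, let $X$ be a canonical Fano variety of dimension
$d\geq2$ and $H\defeq-K_X$. Outside a closed subset of codimension at least
$3$, the variety $X$ is locally analytically the product of a surface with
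Du Val singularities and a smooth germ. In particular, it is an orbifold
there, and the intersection number $c_2^{orb}(\cF).H^{d-2}$ is defined for
every reflexive sheaf $\cF$. We write $c_2^{orb}(X)\defeq c_2^{orb}(\cT_X)$.
For the stringy Chern classes we refer to \cite[Section 1]{BS17}. The
following comparison is standard.

\begin{prop}\label{strorb}
One has $c_2^{str}(X).H^{d-2}\geq c_2^{orb}(X).H^{d-2}$.
\end{prop}

\begin{proof}
Removing a subset of codimension $3$ does not change $A_{d-2}(X)_\Q$. After
such a removal, $X$ has a crepant resolution, and $c_2^{str}(X)$ is the
push-forward of its second Chern class \cite[Proposition 1.1]{BS17}. Let
$S\subseteq X$ be a surface cut out by general members of $|mH|$ for a
sufficiently divisible $m$. Its preimage $\widetilde S$ is the minimal
resolution of $S$, and $K_{\widetilde S}$ is the pullback of $K_S$. Hence the
normal bundle sequences of $S$ and $\widetilde S$ give
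\[ m^{d-2}\big(c_2^{str}(X)-c_2^{orb}(X)\big).H^{d-2}
= c_2(\widetilde S)-c_2^{orb}(S)
=\sum_{x\in S}\Big(r_x+1-\frac1{|G_x|}\Big)\geq0, \]
where $r_x$ is the number of exceptional curves over $x$ and $G_x$ is the
local fundamental group.
\end{proof}

On the smooth locus of $X$, the differential operators of order at most one on
the line bundle $\omega_X^{-1}$ form an extension
\begin{equation}\label{atiyah}
0\to\cO_X\to\cA\to\cT_X\to0 .
\end{equation}
We extend $\cA$ to a reflexive sheaf on $X$ and call it the {\em Atiyah sheaf}.
The commutator of operators defines a Lie bracket on $\cA$, which is
compatible with the bracket of vector fields. The slopes of $\cA$ will be
denoted by
\[ p_1\geq\ldots\geq p_{d+1},\qquad p_1+\ldots+p_{d+1}=1. \]

\begin{prop}\label{bogomolov}
One has
$2\,c_2^{orb}(X).H^{d-2}\geq\big(1-\sum_{i=1}^{d+1}p_i^2\big)H^d$.
\end{prop}

\begin{proof}
The sequence \eqref{atiyah} is exact on the orbifold charts. Therefore,
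\[ 2\,c_2^{orb}(X).H^{d-2}=H^d-2\,\mathrm{ch}_2^{orb}(\cA).H^{d-2}. \]
Let $\cE_1,\ldots,\cE_l$ be the reflexive hulls of the Harder--Narasimhan
quotients of $\cA$, and let $r_1,\ldots,r_l$ be their ranks. Passing to a
reflexive hull can only increase $\mathrm{ch}_2$. The Bogomolov inequality for
semistable orbifold sheaves \cite[Lemma 6.5]{KMM94} and the Hodge index
theorem now give
\[ 2\,\mathrm{ch}_2^{orb}(\cA).H^{d-2}
\leq\sum_{k}\frac{c_1(\cE_k)^2.H^{d-2}}{r_k}
\leq\sum_k\frac{(\deg\cE_k)^2}{r_k}\,H^d=\sum_ip_i^2\cdot H^d.\qedhere \]
\end{proof}

\begin{lem}\label{bracket}
Let $\cF$ be a term of the Harder--Narasimhan filtration of $\cE=\cA$ or
$\cE=\cT_X$. If all slopes of $\cF$ are positive, then $\cF$ is closed under
the Lie bracket.
\end{lem}

\begin{proof}
The bracket induces an $\cO_X$-linear map $\bigwedge^2\cF\to\cE/\cF$. Let $q>0$
be the smallest slope of $\cF$. Modulo torsion, all slopes of the source are
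at least $2q$, while all slopes of the target are less than $q$. So the map is
zero.
\end{proof}

The Sylvester sequence enters through the next lemma. Its first part follows
an argument of Soundararajan \cite{Sou05} (see also \cite{AKN15}).

\begin{lem}\label{sylvester}
Let $x_1\geq\ldots\geq x_n\geq0$ be real numbers with sum $1$, and let $e<n$.
Then each of the following conditions implies the next one:
\begin{enumerate}
\item[(i)] $x_1\cdots x_j\leq x_{j+1}+\ldots+x_n$ for all $1\leq j\leq e$;
\item[(ii)] $x_1+\ldots+x_j\leq\frac1{s_1}+\ldots+\frac1{s_j}$ for all
$1\leq j\leq e$;
\item[(iii)] $x_1^2+\ldots+x_n^2\leq1-2\gamma_e$.
\end{enumerate}
\end{lem}

\begin{proof}
Put
$(t_1,\ldots,t_n)\defeq(\frac1{s_1},\ldots,\frac1{s_e},\frac1{s_{e+1}-1},0,\ldots,0)$
and $\varepsilon_j\defeq\sum_{i\leq j}(t_i-x_i)$.

Assume (i), and suppose that $j\leq e$ is the smallest index with
$\varepsilon_j<0$. Then $x_j>0$, and
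\[ x_1\cdots x_j\leq1-\sum_{i\leq j}x_i<1-\sum_{i\leq j}t_i=t_1\cdots t_j. \]
This contradicts the estimate
\[ \sum_{i\leq j}\log\frac{t_i}{x_i}\leq\sum_{i\leq j}\frac{t_i-x_i}{x_i}
=\sum_{i<j}\varepsilon_i\Big(\frac1{x_i}-\frac1{x_{i+1}}\Big)
+\frac{\varepsilon_j}{x_j}<0. \]

Assume (ii). Then $\varepsilon_j\geq0$ for all $j$, and $\varepsilon_n=0$.
Since $t_i+x_i$ is nonincreasing, summation by parts gives
$\sum_i(t_i-x_i)(t_i+x_i)\geq0$. This is (iii).
\end{proof}

\begin{exam}\label{example}
Put $y\defeq s_{d+1}-1$ and
\[ X_d\defeq\PP\Big(\frac y{s_1},\ldots,\frac y{s_d},1\Big). \]
For instance, $X_2=\PP(3,2,1)$ and $X_3=\PP(21,14,6,1)$. The sum of the weights
is $y$, and each weight divides $y$. So $X_d$ is a $\Q$-factorial Gorenstein
toric Fano variety of Picard number one; in particular, it is canonical. Its
torus-invariant prime divisors are $D_i\equiv t_iH$, where
$(t_1,\ldots,t_{d+1})=(\frac1{s_1},\ldots,\frac1{s_d},\frac1y)$. The Euler
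sequence gives
\[ c_2^{orb}(X_d).H^{d-2}=\sum_{i<k}t_it_k\cdot H^d=\gamma_d\cdot H^d. \]
\end{exam}

\section{Leaves of positive foliations}\label{section2}

In this section, $X$ is an arbitrary normal projective variety of dimension
$d\geq2$ with an ample $\Q$-Cartier divisor $H$. A {\em positive foliation} is
a nonzero saturated subsheaf $\cG\subseteq\cT_X$ that is closed under the Lie
bracket and has only positive slopes. We denote its rank by $j$.

Let $B\subseteq X$ be the intersection of $d-1$ general members of $|m_0H|$,
where $m_0$ is sufficiently large and divisible. Near $B$ the variety $X$ is
smooth and $\cG$ is a subbundle, and $\cN\defeq\cG|_B$ is ample. The germs of
leaves through the points of $B$ form a germ of a $(j+1)$-dimensional complex
submanifold $\Lambda\subseteq B\times X$ along the diagonal copy of $B$. The
normal bundle of $B$ in $\Lambda$ is $\cN$. We use the theorem of
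Bogomolov--McQuillan \cite{BM16} and Bost \cite{Bos01}: {\em since $\cN$ is
ample, the Zariski closure $\Gamma_B$ of $\Lambda$ has dimension $j+1$.}

Consequently, the closures of the general leaves of $\cG$ are the general
fibres of a dominant rational map $X\dashrightarrow T$. Moreover, $\Lambda$ is
an open subset of the normalization of $\Gamma_B$. Resolving singularities
away from $\Lambda$, we obtain a smooth projective variety $G$ with morphisms
\[ f:G\to B,\qquad\nu:G\to X \]
and a section $\sigma\subseteq G$ of $f$ with normal bundle $\cN$. The fibre of
$f$ over a general point $b$ is a resolution of the closure of the leaf
through $b$.

The algebraicity theorem is proved by counting jets along $\sigma$. We combine
this count with the symmetry of the relation ``lying on the same leaf''.

\begin{theo}\label{degree}
Let $\cG$ be a positive foliation of rank $j<d$ with slopes $q_1,\ldots,q_j$,
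and let $F$ be the closure of a general leaf. Then
\[ q_1\cdots q_j\cdot(H^j.F)\leq1. \]
\end{theo}

\begin{proof}
Put $V\defeq H^j.F$, $h\defeq H.B$, and $L\defeq\nu^*H$. Define $\lambda>0$ by
$\lambda^j=q_1\cdots q_jV$. We prove the two inequalities
\begin{equation}\label{twosided}
hV\;\leq\;L^{j+1}\;\leq\;hV(j+1-j\lambda),
\end{equation}
which imply $\lambda\leq1$.

Let $\Gamma\subseteq X\times X$ be the closure of the union of the sets
$F\times F$ over all general leaves. It is irreducible of dimension $d+j$ and
invariant under exchanging the factors. Let $H_1,H_2$ be the two pullbacks of
$H$, and put
\[ a_k\defeq H_1^{d+j-k}.H_2^k.\Gamma . \]
Then $a_j=a_d=V\cdot H^d>0$. By the Khovanskii--Teissier inequalities
\cite[Section 1.6]{Laz04}, the sequence $(a_k)$ is log-concave. Since
$j<j+1\leq d$, we get $a_{j+1}\geq a_j$. The locus over which the first
projection $\Gamma\to X$ has fibres of dimension greater than $j$ has
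codimension at least $2$, so it does not meet $B$. Hence every component of
$\Gamma\cap(B\times X)$ dominates $B$, and this intersection equals $\Gamma_B$
as a cycle. Therefore,
\[ L^{j+1}=m_0^{d-1}a_{j+1}\geq m_0^{d-1}a_j=hV. \]

For the second inequality, consider the vector bundles
$\cE_m\defeq f_*\cO_G(mL)$ for sufficiently divisible $m$. Let $r_m$ be the
rank and $d_m$ the usual degree of $\cE_m$. As $L$ is nef, the asymptotic
Riemann--Roch theorem gives
\[ r_m=\frac{V}{j!}\,m^j+o(m^j),\qquad
d_m=\frac{L^{j+1}}{(j+1)!}\,m^{j+1}+o(m^{j+1}). \]
Filter $\cE_m$ by the order of vanishing along $\sigma$. The $l$-th quotient
embeds into $\mathrm{Sym}^l\cN^*\otimes\cO_B(mH)$. The usual slopes of these
bundles, taken for all $l\geq0$ together, are the numbers
\[ h\,(m-k\cdot q),\qquad k\in\Z_{\geq0}^j,\quad
k\cdot q\defeq k_1q_1+\ldots+k_jq_j. \]
A subsheaf of rank $r$ of a bundle on $B$ has degree at most the sum of the
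$r$ largest slopes of that bundle. So $d_m$ is at most the sum of the $r_m$
largest of the above numbers. The simplex
$\{k\in\R^j_{\geq0}\mid k\cdot q\leq\lambda m\}$ has volume $Vm^j/j!$, and the
mean value of $k\cdot q$ on it is $\lambda mj/(j+1)$. Thus
\[ d_m\leq\frac{hV}{j!}\Big(1-\frac{j\lambda}{j+1}\Big)m^{j+1}+o(m^{j+1}), \]
which proves \eqref{twosided}.
\end{proof}

\begin{rem}\label{nonsat}
Let $\cF\subseteq\cT_X$ be closed under the bracket and have positive slopes,
but not be saturated. The $i$-th slope of its saturation is at least the $i$-th
slope of $\cF$. Hence the saturation is a positive foliation, and Theorem
\ref{degree} also holds with the slopes of $\cF$.
\end{rem}

Now let $P$ be a reduced divisor on $X$, possibly zero. Choose a closed subset
$Z\subseteq X$ of codimension at least $2$ that contains the singular loci of
$X$, $P$, and $\cG$ and the indeterminacy locus of $X\dashrightarrow T$. Choose
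a resolution $\mu:X'\to X$, which is an isomorphism over $X\setminus Z$, such
that $\pi:X'\to T$ is a morphism and $\mu^{-1}(Z\cup P)$ is a simple normal
crossing divisor. Let $F$ be a general fibre of $\pi$, and put
\[ D_F\defeq F\cap\mu^{-1}(Z\cup P),\qquad H_F\defeq\mu^*H|_F . \]
Then $D_F$ is a reduced simple normal crossing divisor, and $H_F$ is semiample
and big. We call $(F,D_F)$ the {\em logarithmic leaf}.

The following proposition is a variant of arguments in
\cite{CP19,Dru17,Ou23}. It rests on the semipositivity theorem of Campana and
Fujino \cite[Theorem 1.1]{Fuj17}: {\em if $(G,D)$ is a projective log canonical
pair, $f:G\to B$ is a surjective morphism to a smooth curve, and $m(K_G+D)$ is
Cartier for some $m>0$, then $f_*\cO_G(m(K_{G/B}+D))$ is nef.}

\begin{prop}\label{threshold}
Let $\cG$ be a positive foliation and $\tau\geq0$. If $K_F+D_F+\tau H_F$ is
pseudo-effective for a general logarithmic leaf, then
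$\deg\cG-\deg P\leq\tau$.
\end{prop}

\begin{proof}
Fix a rational number $\tau'>\tau$. Then $K_F+D_F+\tau'H_F$ is big, so for some
$m>0$ its $m$-th multiple has a nonzero section on the general fibre $F$.
Choose $B$ general, so that it avoids $Z$ and meets $P$ transversally. Then
$\nu^{-1}(Z\cup P)$ is smooth near $\sigma$ and transversal to $\sigma$. So we
may choose $G$ such that $D_G\defeq\nu^{-1}(Z\cup P)$ is a simple normal
crossing divisor, and $D_G.\sigma=P.B$. Since $\nu^*H$ is semiample, there is a
log canonical pair $(G,D)$ with $D\sim_\Q D_G+\tau'\nu^*H$.

Logarithmic pluricanonical forms twisted by multiples of $H$ do not depend on
the chosen log resolution of a leaf. Furthermore, a general point $b\in B$ is a
general point of its leaf. Hence, for sufficiently divisible $m$, the
evaluation map
\[ f_*\cO_G(m(K_{G/B}+D))\to\cO_\sigma(m(K_{G/B}+D)) \]
is nonzero. Its source is nef, and $K_{G/B}|_\sigma=\det\cN^*$. Therefore,
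\[ 0\leq(K_{G/B}+D).\sigma=(-\deg\cG+\deg P+\tau')\,(H.B). \]
It remains to let $\tau'$ tend to $\tau$.
\end{proof}

\section{The inequality for arbitrary canonical Fano varieties}\label{section3}

Let $X$ be a canonical Fano variety of dimension $d\geq2$ and $H=-K_X$. For a
positive foliation on $X$, the divisor $K_{X'}+\mu^*H$ is effective and
$\mu$-exceptional. Restricting it to a logarithmic leaf, we obtain
\begin{equation}\label{canonical}
K_F+H_F\sim_\Q R_F\geq0,\qquad\mathrm{Supp}(R_F)\subseteq D_F .
\end{equation}

Part (i) of the next lemma is a known form of generic nefness (cf.\
\cite{Ou23}). For Picard number one, a bound as in part (ii) is the main
ingredient of \cite{LL25}.

\begin{lem}\label{rankone}
\begin{enumerate}
\item[(i)] All slopes of $\cT_X$ and of $\cA$ are nonnegative.
\item[(ii)] Every subsheaf of rank one of $\cT_X$ has degree at most $1/2$.
\end{enumerate}
\end{lem}

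\begin{proof}
(i) Let $\cG$ be the largest term of the Harder--Narasimhan filtration of
$\cT_X$ with positive slopes. It is a positive foliation by Lemma
\ref{bracket}. By \eqref{canonical} and Proposition \ref{threshold} with $P=0$,
we have $\deg\cG\leq1=\deg\cT_X$. So $\cT_X$ has no negative slope. The claim
for $\cA$ follows from \eqref{atiyah}.

(ii) We may assume that the subsheaf $\cG$ is saturated and has positive
degree. Then it is a positive foliation. By Proposition \ref{threshold} with
$P=0$ and $\tau=0$, the curve $F$ is rational. Now \eqref{canonical} shows that
$H_F$ has degree at least $2$, and Theorem \ref{degree} gives
$\deg\cG\leq1/2$.
\end{proof}

For foliations of rank two we need the following statement about surfaces.

\begin{prop}\label{surface}
Let $F$ be a smooth projective surface, $D$ a reduced simple normal crossing
divisor, and $L$ a semiample and big $\Q$-divisor on $F$. Assume that
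\begin{enumerate}
\item[(a)] $K_F+L\sim_\Q R$ for an effective $\Q$-divisor $R$ supported on $D$;
\item[(b)] the class of $L$ in $H^2(F,\C)$ is a linear combination of the
classes of the components of $D$.
\end{enumerate}
Then $K_F+D+\frac56L$ is pseudo-effective.
\end{prop}

\begin{proof}
Suppose that it is not. Choose $L$ general in its $\Q$-linear equivalence
class, so that $(F,D+\frac56L)$ is dlt. The minimal model program for this pair
\cite{KM98} gives a birational morphism $\varphi:F\to S$ onto a $\Q$-factorial
Mori fibre space. We denote push-forwards by $D_S$, $L_S$, and $R_S$. The pair
$(S,D_S)$ is dlt, one has $L_S\sim_\Q-K_S+R_S$, and $L_S$ is numerically a
linear combination of the components of $D_S$.

Assume first that $S$ is fibred over a curve with general fibre
$C\cong\PP^1$. Then $L_S.C\geq2$, and hence $D_S.C\geq1$. This gives
$(K_S+D_S+\frac56L_S).C\geq-2+1+\frac53>0$, a contradiction.

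So $S$ has Picard number one, and $D_S\neq0$. Put $N\defeq-(K_S+D_S)$. Since
$L_S\equiv N+D_S+R_S$ and $N-\frac56L_S$ is ample,
\begin{equation}\label{five}
N-5(D_S+R_S)\quad\text{is ample.}
\end{equation}
Let $E$ be a component of $D_S$. By adjunction, $N.E\leq2$. Any other component
of $D_S$ would meet $E$, and it would do so at a smooth point of $S$ because
the pair is dlt. Then \eqref{five} would give $N.E>5$. Therefore $D_S=E$, the
pair $(S,E)$ is plt, and $R_S=(A-1)E$ for some $A\geq1$. Moreover,
$E\cong\PP^1$, and near each point of $E$ the pair $(S,E)$ is analytically an
affine toric surface with an invariant curve. Let $m_i$ be the orders of the
cyclic quotient singularities of $S$ on $E$, and put $e\defeq E^2>0$. By
\eqref{five},
\begin{equation}\label{delta}
\delta\defeq N.E=2-\sum_i\Big(1-\frac1{m_i}\Big)>5Ae .
\end{equation}
In particular, there are at most three singular points on $E$. If there are
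three, then their orders are $(2,2,m)$, $(2,3,3)$, $(2,3,4)$, or $(2,3,5)$. In
each case $\delta\leq2/\mathrm{lcm}(m_i)\leq2e$, which contradicts
\eqref{delta}.

It remains to consider at most two singular points. We allow $m_i=1$, so that
$\delta=\frac1{m_1}+\frac1{m_2}$. Represent the two toric germs by cones
$\langle u_0,u_1\rangle$ and $\langle u_0,u_2\rangle$ in $\Z^2$, where the
primitive vector $u_0$ corresponds to $E$ and the primitive vectors $u_1,u_2$
lie on opposite sides of $\R u_0$. The two germs determine $E^2$ modulo $\Z$,
and shearing one cone along $u_0$ changes the self-intersection of the toric
curve by an arbitrary integer. So we may assume that this self-intersection is
$e$, that is,
\[ \frac{u_1}{m_1}+\frac{u_2}{m_2}+eu_0=0 . \]
In particular, $u_1$ and $u_2$ are linearly independent.

Let $\psi$ be the function that is linear on both cones and satisfies
$\psi(u_0)=A$ and $\psi(u_1)=\psi(u_2)=1$. It computes the log discrepancies of
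toric divisors with respect to $(S,-R_S)$. As $L$ is nef, the negativity lemma
gives $\varphi^*L_S=L+R'$ with $R'\geq0$. Thus
$\varphi^*(K_S-R_S)=K_F-R-R'$. Since $F$ is smooth, all log discrepancies of
$(S,-R_S)$ are at least $1$. Hence $\psi\geq1$ on all nonzero lattice points of
both cones.

Put $q_i\defeq1/(m_i(\delta+Ae))$ and assume that $q_1\geq q_2$. Then
\[ q_1u_1+q_2u_2+(1-q_1-q_2)\frac{u_0}A=0 . \]
For nonnegative integers $a_1,a_2$, not both zero, and
$t\defeq\max(a_1/q_1,a_2/q_2)$, the lattice point
\[ -a_1u_1-a_2u_2=(tq_1-a_1)u_1+(tq_2-a_2)u_2+t(1-q_1-q_2)\frac{u_0}A \]
lies in one of the two cones. The value of $\psi$ at this point is
$t-a_1-a_2$, so $t\geq1+a_1+a_2$. Taking $(a_1,a_2)=(1,0)$ and $(1,1)$, we
obtain $q_1\leq\frac12$ and $q_2\leq\frac13$. Therefore,
$\delta/(\delta+Ae)=q_1+q_2\leq\frac56$. This contradicts \eqref{delta}.
\end{proof}

\begin{prop}\label{slopes}
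The slopes of the Atiyah sheaf of a canonical Fano variety of dimension
$d\geq2$ satisfy $p_1\leq\frac12$ and $p_1+p_2\leq\frac56$.
\end{prop}

\begin{proof}
All $p_i$ are nonnegative by Lemma \ref{rankone}(i). If $p_1=p_2$, then clearly
$p_1\leq\frac12$. If $p_1>p_2$, then $\cA$ has a subsheaf of rank one and degree
$p_1>0$. It is not contained in $\cO_X$, so it embeds into $\cT_X$, and
$p_1\leq\frac12$ by Lemma \ref{rankone}(ii).

If $p_2=p_3$, then $p_1+2p_2\leq1$, and so $p_1+p_2\leq\frac34$. Assume that
$p_2>p_3$. Then the Harder--Narasimhan filtration of $\cA$ has a term $\cF$ of
rank two with positive slopes $p_1,p_2$. If $\cF\cap\cO_X\neq0$, then the image
of $\cF$ in $\cT_X$ has rank one and degree at least $p_1+p_2$. In this case
$p_1+p_2\leq\frac12$.

So we may assume that $\cF$ embeds into $\cT_X$. By Lemma \ref{bracket} and
Remark \ref{nonsat}, its saturation $\cG\subseteq\cT_X$ is a positive foliation.
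Let $P$ be the reduced divisorial part of the support of $\cG/\cF$. Then
\[ p_1+p_2=\deg\cF\leq\deg\cG-\deg P . \]
Choose $Z$ so large that $\cF=\cG$ outside $Z\cup P$. There, the inclusion
$\cG=\cF\subseteq\cA$ is a connection on $\omega_X^{-1}$ along the leaves. It is
flat because $\cF$ is closed under the bracket. Hence the class of $H_F$
vanishes in $H^2(F\setminus D_F,\C)$, so it is a linear combination of the
components of $D_F$. Together with \eqref{canonical}, this shows that
$(F,D_F,H_F)$ satisfies the assumptions of Proposition \ref{surface}. Now
Proposition \ref{threshold} gives $\deg\cG-\deg P\leq\frac56$.
\end{proof}

\begin{theo}\label{main}
Let $X$ be a canonical Fano variety of dimension $d\geq2$. Then
\[ c_2^{str}(X).c_1(X)^{d-2}\;\geq\;c_2^{orb}(X).c_1(X)^{d-2}
\;\geq\;\frac{11}{36}\,c_1(X)^d . \]
The second inequality is an equality for $X=\PP(1,2,3)$.
\end{theo}

\begin{proof}
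By Lemma \ref{rankone}(i) and Proposition \ref{slopes}, the slopes of $\cA$
satisfy condition (ii) of Lemma \ref{sylvester} with $e=2$. Thus
$\sum p_i^2\leq1-2\gamma_2$. It remains to apply Propositions \ref{strorb} and
\ref{bogomolov} and Example \ref{example}.
\end{proof}

\begin{coro}\label{weak}
Let $Y$ be a projective variety of dimension $d\geq2$ with at worst canonical
singularities such that $-K_Y$ is nef and big. Then
\[ c_1(Y)^d\leq\frac{36}{11}\,c_2^{str}(Y).c_1(Y)^{d-2}. \]
In particular, $c_1(Y)^d\leq\frac{36}{11}\,c_2(Y).c_1(Y)^{d-2}$ for all smooth
and all terminal weak Fano varieties.
\end{coro}

\begin{proof}
By the base point free theorem, there is a crepant birational morphism from $Y$
to a canonical Fano variety $X$. Computing both stringy Chern classes on a
common log resolution shows that $c_2^{str}(Y)$ pushes forward to
$c_2^{str}(X)$. So the first claim follows from Theorem \ref{main}. A terminal
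variety is smooth in codimension $2$, so that $c_2^{str}(Y)=c_2(Y)$.
\end{proof}

\begin{coro}\label{CY}
Let $X$ be a Gorenstein canonical Fano variety of dimension $d\geq3$ such that
$|-K_X|$ is base point free. Let $Y\in|-K_X|$ be a generic Calabi--Yau
hypersurface and $H_Y\defeq-K_X|_Y$. Then
\[ c_2^{str}(Y).H_Y^{d-3}\geq\frac{11}{36}\,H_Y^{d-1}. \]
\end{coro}

\begin{proof}
By \cite[Theorem 1.3]{BS17}, the push-forward of $c_2^{str}(Y)$ to $X$ equals
\[ [Y].\big(c_2^{str}(X)-c_1(X).[Y]+[Y]^2\big)=c_1(X).c_2^{str}(X). \]
Now apply Theorem \ref{main}.
\end{proof}

\section{Gorenstein Fano varieties of Picard number one}\label{section4}

In this section, $X$ is a $\Q$-factorial canonical Fano variety of Picard
number one and dimension $d\geq2$ such that $H=-K_X$ is Cartier. We use the
integrality of $H$ to treat foliations of all ranks. The study of the
coefficients $\delta_i$ in the next proof is in the spirit of
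\cite{AD13,LL25}.

\begin{lem}\label{integral}
Let $\cG$ be a positive foliation of rank $k<d$ on $X$, and let $V$ be the
$H$-degree of the closure of a general leaf. Then $1-\deg\cG\geq1/V$.
\end{lem}

\begin{proof}
We use $\mu:X'\to X$ and $\pi:X'\to T$ from Section \ref{section2}. Let $E_i$ be
the $\mu$-exceptional prime divisors that dominate $T$, and let $a_i\geq0$ be
their discrepancies. Put $K_\cG\defeq-c_1(\cG)\equiv-(\deg\cG)H$. Over a dense
open subset of $T$ we can write
\[ \mu^*K_\cG=K_{X'/T}+\sum_i\delta_iE_i,\qquad\delta_i\in\Q . \]
Restricting to $F$, we get
$(1-\deg\cG)H_F\equiv\sum_i(a_i+\delta_i)E_i|_F$. Thus
\[ (1-\deg\cG)\,V=\sum_i(a_i+\delta_i)\,e_i,\qquad
e_i\defeq H_F^{k-1}.E_i|_F\in\Z_{\geq0}. \]
It suffices to show that some $e_i$ is positive, and that $e_i>0$ implies
$\delta_i\geq1$.

Since $\dim T>0$, there is a prime divisor $D\subseteq X'$ that is not
$\mu$-exceptional and does not dominate $T$. The divisor $\mu^*\mu_*D$ is
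numerically a positive multiple of $\mu^*H$, and its restriction to $F$ is
supported on the $E_i$. So some $e_i$ is positive.

Let $E=E_i$ and $\delta=\delta_i$ with $e_i>0$. Choose a general point $x'$ of a
component of $E\cap F$ that is not contracted by $\mu$. Near $x'$ there are
analytic coordinates $(\zeta,w_2,\ldots,w_k,t)$ such that $E=\{\zeta=0\}$, the
coordinates $t$ come from $T$, and the $w_l$ are pullbacks of functions on $X$.
Let $\widetilde U$ be the index one cover of $K_\cG$ over a neighbourhood of
$\mu(x')$. It is \'etale in codimension one. For a suitable $n\geq1$, the
substitution $\zeta=z^n$ lifts $\mu$ to a generically finite holomorphic map
\[ \widetilde\mu:(z,w,t)\mapsto\widetilde\mu(z,w,t)\in\widetilde U . \]
Let $\theta$ be a local generator of the determinant of the induced foliation
on $\widetilde U$. Up to units, its pullback is
\[ \zeta^{\delta}\,\partial_\zeta\wedge\partial_{w_2}\wedge\ldots\wedge\partial_{w_k}
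=\tfrac1n\,z^{\varepsilon}\,\partial_z\wedge\partial_{w_2}\wedge\ldots\wedge\partial_{w_k},
\qquad\varepsilon\defeq n(\delta-1)+1\in\Z . \]
As $\widetilde U$ is normal, contracting $\theta$ with
$dw_2\wedge\ldots\wedge dw_k$ gives a holomorphic vector field on
$\widetilde U$. Its pullback is $uz^\varepsilon\partial_z$ for a unit $u$. Let
$\Phi_\tau$ be its local flow.

Suppose that $\delta<1$, so that $\varepsilon\leq0$. Then
$\tau(z,w,t)\defeq\int_0^zu^{-1}z^{-\varepsilon}dz$ is holomorphic, and
\[ \widetilde\mu(z,w,t)=\Phi_{\tau(z,w,t)}\big(\widetilde\mu(0,w,t)\big), \]
because both sides solve the same initial value problem in $z$. Since $E$ is
exceptional, the map $(w,t)\mapsto\widetilde\mu(0,w,t)$ has rank at most $d-2$.
Hence $\widetilde\mu$ has rank at most $d-1$, a contradiction.
\end{proof}

\begin{prop}\label{prodsum}
The slopes of $\cA$ satisfy $p_1\cdots p_j\leq p_{j+1}+\ldots+p_{d+1}$ for all
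$1\leq j\leq d$.
\end{prop}

\begin{proof}
All $p_i$ lie in $[0,1]$, so the claim is clear if $p_j=p_{j+1}$. Otherwise the
Harder--Narasimhan filtration of $\cA$ has a term $\cF$ with positive slopes
$p_1,\ldots,p_j$. By Lemma \ref{bracket}, the saturation $\cG$ of its image in
$\cT_X$ is a positive foliation. Its rank $k$ is $j$ or $j-1$, and
$\deg\cG\geq\deg\cF$. Let $V$ be the $H$-degree of the closure of a general leaf
of $\cG$. We show that
\begin{equation}\label{sandwich}
p_1\cdots p_j\leq\frac1V\leq1-\deg\cF .
\end{equation}

For $k<d$, the second inequality follows from Lemma \ref{integral}. For $k=d$,
we have $j=d$ and $V=H^d$, and $(1-\deg\cF)H^d$ is a nonnegative integer. If it
were zero, then $\cF\to\cT_X$ would be an isomorphism in codimension one. This
would give a holomorphic connection on the ample line bundle $\cO_B(H)$ over a
general complete intersection curve $B$, which is impossible.

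For the first inequality, let $\widehat X$ be the normal projective cone over
$(X,H)$, and let $\widehat H$ be the ample Cartier divisor at infinity. Then
$\widehat H^{d+1}=H^d$. Denote by $\rho$ the projection to $X$ from the vertex.
Local sections of $\cA$ are the $\C^*$-invariant vector fields on the cone, so
$\rho^*\cF$ defines a subsheaf of $\cT_{\widehat X}$ that is closed under the
bracket. Pullback by $\rho$ preserves degrees. The Harder--Narasimhan
filtration of $\rho^*\cF$ is $\C^*$-invariant and therefore comes from $X$. So
the slopes of $\rho^*\cF$ are $p_1,\ldots,p_j$.

Let $M$ be the closure of a general leaf of $\rho^*\cF$. Since $j<d+1$, Theorem
\ref{degree} and Remark \ref{nonsat} give
$p_1\cdots p_j\cdot(\widehat H^j.M)\leq1$. If $k=j-1$, then $M$ is the cone over
the closure of a leaf of $\cG$, and $\widehat H^j.M=V$. If $k=j$, then $M$
projects generically finitely onto the closure of a leaf of $\cG$. On the
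blow-up of the vertex, $\widehat H$ and $\rho^*H$ are nef, and
$\widehat H-\rho^*H$ is equivalent to the exceptional section. So
$\widehat H^j.M\geq(\rho^*H)^j.M\geq V$. This proves \eqref{sandwich}.
\end{proof}

\begin{theo}\label{picone}
Let $X$ be a $\Q$-factorial Gorenstein canonical Fano variety of Picard number
one and dimension $d\geq2$. Then
\[ c_2^{orb}(X).c_1(X)^{d-2}\geq\gamma_d\cdot c_1(X)^d . \]
Equality holds for the weighted projective space $X_d$.
\end{theo}

\begin{proof}
Combine Proposition \ref{prodsum}, Lemma \ref{sylvester} with $e=d$,
Proposition \ref{bogomolov}, and Example \ref{example}.
\end{proof}

\section{Applications to reflexive polytopes}\label{section5}

Let $M$ and $N$ be dual lattices of rank $d\geq2$. Let $\Delta\subseteq M_\R$ be
a reflexive polytope, and let $u_1,\ldots,u_n\in N$ be the vertices of
$\Delta^*$. The facet $\theta_i\preceq\Delta$ dual to $u_i$ is cut out by the
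affine function $\ell_i\defeq\langle\cdot,u_i\rangle+1$. In this section we put
\[ p_i\defeq\frac{v(\theta_i)}{v(\Delta)}, \]
and we number the facets such that $p_1\geq\ldots\geq p_n>0$. All facets have
lattice distance one from the origin, so $\sum p_i=1$. Minkowski's relation
between the facet normals of a polytope gives
\begin{equation}\label{minkowski}
\sum_{i=1}^np_iu_i=0,\qquad\text{that is,}\qquad\sum_{i=1}^np_i\ell_i=1 .
\end{equation}

The following lemma is a convex-geometric counterpart of \eqref{sandwich}.

\begin{lem}\label{subspace}
Let $\{u_i\}_{i\in I}$ be a basis of a subspace $W\subseteq N_\R$ of dimension
$k$, where $0<k<d$. Then
\[ \sum_{u_i\notin W}p_i\geq\frac1{k+1}\prod_{i\in I}p_i . \]
\end{lem}

\begin{proof}
The image $\Pi$ of $\Delta$ in $M_\R/W^\perp$ is a $k$-dimensional lattice
polytope with the origin in its interior. Put $V\defeq v(\Pi)$. By
\eqref{minkowski}, the integral affine functions $\ell_i$ with $i\in I$ embed
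$\Pi$ into the simplex $\{z\in\R^I_{\geq0}\mid\sum p_iz_i\leq1\}$. Therefore,
$V\cdot\prod_{i\in I}p_i\leq1$.

For $x\in\Pi$, let $\Delta_x$ be the fibre of $\Delta$ over $x$. If $x\neq0$, the
ray from $x$ through the origin leaves $\Pi$ at a point $x'$ of some facet. Let
$h$ be the lattice distance from this facet. Then $h(0)\geq1$. Also
$h(x)\leq V$, because $\Pi$ contains the pyramid over the facet with apex $x$.
So $0=\lambda x+(1-\lambda)x'$ with $\lambda=h(0)/h(x)\geq1/V$. By convexity,
$\Delta_0$ contains a translate of $\frac1V\Delta_x$. Integrating over $\Pi$, we
obtain for $\varepsilon>0$
\[ v(\Delta+\varepsilon\Delta_0)\geq\Big(1+\frac\varepsilon V\Big)^{d-k}v(\Delta). \]
On the other hand, $\Delta+\varepsilon\Delta_0$ is contained in the polytope
given by $\ell_i\geq0$ for $u_i\in W$ and $\ell_i\geq-\varepsilon$ for
$u_i\notin W$. The normalized volume of this polytope is
$v(\Delta)+\varepsilon d\sum_{u_i\notin W}v(\theta_i)+O(\varepsilon^2)$.
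Comparing the linear terms gives
\[ \sum_{u_i\notin W}p_i\geq\frac{d-k}{dV}\geq\frac1{(k+1)V}.\qedhere \]
\end{proof}

For simplices, the next statement is the product-sum inequality of Averkov
\cite{Ave12}. The first half of the proof is his argument.

\begin{prop}\label{toricprodsum}
One has $p_1\cdots p_j\leq p_{j+1}+\ldots+p_n$ for all $1\leq j\leq d$.
\end{prop}

\begin{proof}
Suppose that the inequality fails for some $j$. The $j$ linear forms
$a_i/p_i-(a_1+\ldots+a_j)$ in the variables $a_1,\ldots,a_j$ have determinant
\[ \frac{p_{j+1}+\ldots+p_n}{p_1\cdots p_j}\in(0,1). \]
By Minkowski's theorem on linear forms, there is a nonzero $a\in\Z^j$ with
\[ (m-1)p_i<a_i<(m+1)p_i\quad(1\leq i\leq j),\qquad m\defeq a_1+\ldots+a_j . \]
If $m=0$, then $a=0$. So after changing the sign of $a$ we may assume that
$m\geq1$, and then all $a_i$ are positive. Put $a_i\defeq0$ for $i>j$. By
\eqref{minkowski},
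\[ -\sum_{i=1}^ja_iu_i=\sum_{i=1}^n\big((m+1)p_i-a_i\big)u_i . \]
The coefficients on the right are positive and have sum $1$. So this is an
interior lattice point of $\Delta^*$, and hence it is the origin.

It follows that the span $W$ of $u_1,\ldots,u_j$ has a basis $\{u_i\}_{i\in I}$
with $I\subseteq\{1,\ldots,j-1\}$. Its dimension $k$ satisfies $0<k<d$ and
$p_j\leq1/j\leq1/(k+1)$. By Lemma \ref{subspace},
\[ p_{j+1}+\ldots+p_n\geq\sum_{u_i\notin W}p_i\geq p_j\prod_{i\in I}p_i
\geq p_1\cdots p_j, \]
a contradiction.
\end{proof}

Let $X$ be the Gorenstein toric Fano variety defined by the normal fan of
$\Delta$, and let $H=-K_X$. Then $H^d=v(\Delta)$. The cone dual to a face
$\theta$ of dimension $d-2$ has multiplicity $v(\theta^*)$. So the Euler
sequence and \cite[Theorem 3.5]{BS17} give
\[ c_2^{orb}(X).H^{d-2}
=\sum_{\substack{\theta\preceq\Delta\\\dim(\theta)=d-2}}\frac{v(\theta)}{v(\theta^*)},
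\qquad
c_2^{str}(X).H^{d-2}
=\sum_{\substack{\theta\preceq\Delta\\\dim(\theta)=d-2}}v(\theta)\cdot v(\theta^*). \]

\begin{theo}\label{toric}
Let $\Delta$ be a reflexive polytope of dimension $d\geq2$. Then
\[ \sum_{\substack{\theta\preceq\Delta\\\dim(\theta)=d-2}}v(\theta)\cdot v(\theta^*)
\;\geq\sum_{\substack{\theta\preceq\Delta\\\dim(\theta)=d-2}}\frac{v(\theta)}{v(\theta^*)}
\;\geq\;\gamma_d\cdot v(\Delta). \]
The second inequality is sharp for every $d$. Moreover,
\[ \lim_{d\to\infty}\ \min_\Delta\ \frac1{v(\Delta)}
\sum_{\substack{\theta\preceq\Delta\\\dim(\theta)=d-2}}v(\theta)\cdot v(\theta^*)
=\gamma_\infty=\frac12\bigg(1-\sum_{i=1}^\infty\frac1{s_i^2}\bigg), \]
where the minimum is taken over all $d$-dimensional reflexive polytopes.
\end{theo}

\begin{proof}
Let $D_1,\ldots,D_n$ be the torus-invariant prime divisors of $X$. Then
$H=\sum D_i$ and $\deg D_i=p_i$. The $D_i$ are $\Q$-Cartier near a general
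complete intersection surface, and the Hodge index theorem on this surface
gives $D_i^2.H^{d-2}\leq p_i^2H^d$. Therefore,
\[ 2\,c_2^{orb}(X).H^{d-2}=2\sum_{i<k}D_i.D_k.H^{d-2}
\geq\Big(1-\sum_ip_i^2\Big)H^d\geq2\gamma_d\,H^d \]
by Proposition \ref{toricprodsum} and Lemma \ref{sylvester}. Equality holds for
the variety $X_d$ from Example \ref{example}.

In the fan of $X_d$, the cone corresponding to $D_i\cap D_{d+1}$ has
multiplicity $s_i$ for $1\leq i\leq d$, and all other $2$-dimensional cones are
smooth. Hence
\[ \frac{c_2^{str}(X_d).H^{d-2}}{H^d}
=\gamma_d+\frac1{s_{d+1}-1}\sum_{i=1}^d\Big(s_i-\frac1{s_i}\Big). \]
The right-hand side tends to $\gamma_\infty$, which proves the last claim.
\end{proof}

Let $\psi_0(\Delta),\ldots,\psi_d(\Delta)$ be the coefficients in the numerator
of the Ehrhart power series of $\Delta$. Their sum is $v(\Delta)$. The global
version of Hertling's conjecture studied by Douai \cite{Dou18} concerns the
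lower bound $d/12$ for the variance of this distribution. For reflexive
polytopes we obtain the asymptotically optimal improvement of this bound.

\begin{coro}
Let $\Delta$ be a reflexive polytope of dimension $d\geq2$. Then
\[ \frac1{v(\Delta)}\sum_{\alpha=0}^d\psi_\alpha(\Delta)\Big(\alpha-\frac d2\Big)^2
\geq\frac d{12}+\frac{\gamma_d}6, \]
and the minimal excess of the left-hand side over $d/12$ tends to
$\gamma_\infty/6$ as $d\to\infty$.
\end{coro}

\begin{proof}
The stringy Libgober--Wood identity \cite[Theorem 5.2]{BS17} states that
\[ \sum_{\alpha=0}^d\psi_\alpha(\Delta)\Big(\alpha-\frac d2\Big)^2
=\frac d{12}\,v(\Delta)+\frac16
\sum_{\substack{\theta\preceq\Delta\\\dim(\theta)=d-2}}v(\theta)\cdot v(\theta^*). \]
It remains to apply Theorem \ref{toric}.
\end{proof}

\end{document}
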